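\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\def \R{\mathbb{R}}
\def \cJ{{\mathcal J}}
\def \cH{{\mathcal H}}
\def \cA{{\mathcal A}}
\def \eps{\varepsilon}
\def \ud{{\mathrm d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Hele-Shaw flows with drift]{On the regularity of free boundaries for Hele-Shaw flows with drift and for heterogeneous dams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the arrival time of a Hele-Shaw flow with drift and source is locally Lipschitz, and that the free boundary is $C^{1,\gamma}$ near every point where the dry region has positive upper density. The results hold in any dimension, outside the transported initial support, and need no flatness assumption. For stationary flows there are no exceptional points: the free surface of a heterogeneous dam is $C^{1,\gamma}$, and it is smooth when the data are smooth.
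\end{abstract}

\maketitle

\section{Introduction}
Many models of transport and growth under a density constraint lead to the Hele-Shaw flow with drift,
\begin{equation}\label{eq:euler}
\partial_t\rho+\dv(\rho b)=\dv(A\nabla P)+f\rho,\qquad 0\le\rho\le1,\quad P\ge0,\quad P(1-\rho)=0.
\end{equation}
It describes congested crowds \cite{MRS,AKY} and tumour growth \cite{PQV}, and it is the stiff limit of the porous medium equation with a drift \cite{KPW}. Its stationary solutions with $f=0$ solve the dam problem for a heterogeneous medium \cite{Alt79,BKS}. Weak solutions are well understood. Much less is known about the free boundary, which separates the saturated region from the dry one.

If $b=0$ and $A$ does not depend on time, the time integral of the pressure solves an obstacle problem \cite{Bai,EJ}. This gives access to Caffarelli's theory \cite{Caf77,Caf98}: the free boundary is regular wherever the dry region has positive density. A general drift destroys the reduction. In coordinates that follow the drift the coefficients depend on time, and the integrated equation acquires a memory term of the same order as its principal part (see \cite{Ste} for equations of this type). The memory is short only if the free boundary never waits, that is, if the time at which it reaches a point depends continuously on the point.

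The results that we know in the presence of a drift are perturbative. Kim and Zhang \cite{KZ}, extending the approach of \cite{CJK07}, show that a free boundary close to a Lipschitz graph with small constant is Lipschitz. They reach $C^{1,\gamma}$ regularity only when there is no drift. Zhang \cite{Zh} obtains $C^1$ regularity for small Lipschitz constants. Without drift, Collins, Jacobs and Kim \cite{CJK} prove that the arrival time is H\"older continuous and then apply the theory of the obstacle problem. For dams, the free surface is analytic in any dimension when the medium is homogeneous \cite{Alt77}. For a general heterogeneous medium it is known to be continuous in dimension two \cite{Chi,CL}. As far as we know, its smoothness in dimension two and even its continuity in higher dimensions have remained open.

This paper answers both regularity questions. For the evolution problem we show that the arrival time is locally Lipschitz (Theorem \ref{thm:lip}) and that Caffarelli's alternative holds (Theorem \ref{thm:reg}). In particular, Lipschitz free boundaries are $C^{1,\gamma}$ whatever their Lipschitz constant. For the dam problem we show that the free surface is $C^{1,\gamma}$ in every dimension, with no singular points, and $C^\infty$ for smooth data (Theorem \ref{thm:dam}). We consider points that lie downstream of an open dry set, and we take the drift in $C^{1,\alpha}$. The latter is more than is required in \cite{KZ,Chi,CL}.

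Our starting point is the argument by which Cai, De Angelis and Palczewski \cite{CDP}, building on \cite{DeA}, prove continuity of optimal stopping surfaces. A discontinuity produces a flat piece of boundary. They integrate the equation along that piece against a test function, move the derivatives onto the test function and the coefficients, and use the vanishing Cauchy data to contradict the sign of the derivative along the piece. For us the flat piece is a waiting interval and the derivative along it is the pressure. Integration along the interval shows that the pressure is on average $O(r^2)$ at distance $r$, while its positivity forces it to be at least $r^{1+\eps}$. The quantitative form of this contradiction makes the memory term small by a power of $r$. We then remove the loss $\eps$ by running Caffarelli's maximum principle for directional derivatives \cite{Caf98} through all scales. The idea of feeding continuity of the arrival time back into the obstacle problem comes from \cite{CJK}.

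Section \ref{sec:setting} describes the problem in moving coordinates and lists the classical tools. Continuity of the arrival time is proved in Section \ref{sec:cont}. Section \ref{sec:reg} contains the regularity theorems and the application to dams, and Section \ref{sec:last} discusses what is left open.

\section{Setting}\label{sec:setting}
Let $n\ge2$, let $\Omega\subset\R^n$ be open and let $S\in(0,\infty)$. We study the problem
\begin{equation}\label{eq:main}
h\,\partial_t\chi=\dv(a\nabla p)+q\chi,\qquad 0\le\chi\le1,\quad p\ge0,\quad p(1-\chi)=0
\end{equation}
in $(0,S)\times\Omega$, with $\chi(0,\cdot)=0$. Thus $\Omega$ is initially dry. Liquid enters through $\partial\Omega$, where no condition is imposed. The next assumption holds throughout.

\begin{assumption}\label{ass:coef}
There are $\lambda\in(0,1]$, $L\ge1$ and $\alpha\in(0,\frac12]$ such that:
\begin{itemize}
\item[(i)] {\em (Ellipticity)} The matrix $a$ is symmetric, $\lambda I\le a\le\lambda^{-1}I$ and $\lambda\le h\le\lambda^{-1}$.
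\item[(ii)] {\em (Regularity)} $|a(t,x)-a(s,y)|+|h(t,x)-h(s,y)|\le L(|t-s|+|x-y|^\alpha)$.
\item[(iii)] {\em (The source)} The function $q$ is measurable and $0\le q\le L$.
\end{itemize}
\end{assumption}

A \emph{solution} is a pair $p\in L^2_{loc}([0,S);H^1_{loc}(\Omega))$, $\chi\in L^\infty$ that satisfies the constraints in \eqref{eq:main} a.e., and such that
\begin{equation}\label{eq:weak}
\iint\big[\chi\,\partial_t(h\varphi)-a\nabla p\cdot\nabla\varphi+q\chi\varphi\big]\ud x\,\ud t=0\qquad\text{for all }\varphi\in C_c^\infty([0,S)\times\Omega).
\end{equation}
We fix a solution and put
\[
w(t,x):=\int_0^tp(s,x)\,\ud s.
\]
A constant is \emph{universal} if it depends only on $n,\lambda,L,\alpha,S$. When the centre $y$ is clear we write $\|v\|_{m,r}:=(|B_r|^{-1}\int_{B_r(y)}|v|^m)^{1/m}$.

\subsection{Two examples}\label{sec:ex}
The following problems reduce to \eqref{eq:main}.
\vspace{5pt}

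\noindent{(i) \em Flows with drift}. Let $(\rho,P)$ be a distributional solution of \eqref{eq:euler} in $(0,S)\times\R^n$, with $P\in L^2(0,S;H^1_{loc})$ and initial datum $\rho_0$. Assume that $A$ is symmetric, uniformly elliptic and Lipschitz, that $b\in L^\infty(0,S;C^{1,\alpha})$, and that $f$ is bounded with $f\ge\dv b$. Let $\Phi_t$ be the flow of $b$ and let $\Omega$ be a bounded open set on which $\rho_0=0$. Set $\chi=\rho(t,\Phi_t)$, $p=P(t,\Phi_t)$ and
\[
h=\det D\Phi_t,\qquad a=h\,(D\Phi_t)^{-1}A(t,\Phi_t)(D\Phi_t)^{-\top},\qquad q=h\,(f-\dv b)(t,\Phi_t).
\]
Testing \eqref{eq:euler} with the Lipschitz function $\varphi(t,\Phi_t^{-1})$ gives \eqref{eq:weak}, and Assumption \ref{ass:coef} holds. Only the data along the trajectories issued from $\Omega$ play a role. Since $f$ is merely bounded, it may depend on the solution, for instance through a nutrient.
\vspace{5pt}

\noindent{(ii) \em Heterogeneous dams}. In an open set $D\subset\R^n$, the pressure $u\in H^1_{loc}(D)$ and the saturation $\rho$ satisfy
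\begin{equation}\label{eq:dam}
\dv(A\nabla u+\rho\,G)=0,\qquad 0\le\rho\le1,\quad u\ge0,\quad u(1-\rho)=0.
\end{equation}
For a dam, $A$ is the permeability and $G=Ae_n$. Other fields $G$ arise in lubrication. This is a stationary case of (i), with $b=-G$ and $f=0$. The sign condition becomes $\dv G\ge0$, which is the usual assumption in this theory \cite{Chi,CL}.

\subsection{Classical tools}
Fix constants $a_0,h_0$ as in Assumption \ref{ass:coef}(i). A \emph{model solution} is a function $V\ge0$ with $\dv(a_0\nabla V)=h_01_{\{V>0\}}$. For a unit vector $\nu$, an example is
\[
U_\nu(x):=\frac{h_0}{2\,a_0\nu\cdot\nu}\,\big((x\cdot\nu)^+\big)^2.
\]
After a linear change of variables, the following facts can be found in \cite{Caf98} and \cite{PSU}. All constants depend only on $n$ and $\lambda$.
\begin{itemize}
\item[(O1)] In a ball there is a unique model solution with given non-negative $H^1$ boundary data. Locally uniform limits of model solutions are model solutions. If $V$ is a model solution in $B_r(y)$, then $V\le C(V(y)+r^2)$ in $B_{r/2}(y)$. If also $V(y)\le2r^2$, then $|D^2V|\le C$ and $|\nabla V|\le C\sqrt V$ in $B_{r/2}(y)$.
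\item[(O2)] There is $c_0\in(0,1)$ such that a model solution in $B_r(y)$ with $V\le c_0r^2$ vanishes in $B_{r/2}(y)$.
\item[(O3)] A model solution in $\R^n$ with bounded Hessian is convex. If moreover $0\in\partial\{V>0\}$ and $\{V=0\}$ has positive measure, then $s^{-2}V(s\,\cdot)\to U_\nu$ locally uniformly as $s\to0$, for some $\nu$.
\item[(O4)] There are $\eps_0,\gamma_0\in(0,1)$ with the following property. Let $V$ be a model solution in $B_1$ with $|V-U_\nu|\le\eps_0$. Then $V(0)\ge c\dist(0,\{V=0\})^2$, and each $z\in\partial\{V>0\}\cap B_{1/4}$ has a unit vector $\nu_z$ with
\[
|V(x)-U_{\nu_z}(x-z)|\le C|x-z|^{2+\gamma_0}\quad\text{in }B_1.
\]
\end{itemize}
Statement (O4) expresses that a flat free boundary is a $C^{1,\gamma_0}$ graph, with $V$ of class $C^{2,\gamma_0}$ up to it. We also use two facts about the operator $\dv(a(t,\cdot)\nabla)$ at a fixed time.
\begin{itemize}
\item[(E1)] If $\mathcal O\subset B_r(y)$ is open, $v\in H^1(\mathcal O)$ and $\dv(a\nabla v)\ge\dv F+R$ in $\mathcal O$, then
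\[
\sup_{\mathcal O}v\le\sup_{\partial\mathcal O}v^++Cr\|F1_{\mathcal O}\|_{2n,r}+Cr^2\sup|R|.
\]
\item[(E2)] There is a universal $s_*>0$ with the following property. Let $s\le s_*$ and let $v\ge0$ be a continuous supersolution in $B_s(z)$. If $v\ge m$ on a ball of radius $\sigma s$ contained in $B_{s/2}(z)$, then $v(x)\ge c_\sigma m\,\dist(x,\partial B_s(z))/s$ in $B_s(z)$.
\end{itemize}
The first is \cite[Thm.\ 8.16]{GT}. The second is Hopf's lemma. It follows from the weak Harnack inequality and comparison with the solution in $B_s\setminus B_{s/2}$ that equals $1$ on the inner sphere and $0$ on the outer one. By \cite[Thm.\ 8.33]{GT}, after rescaling, that solution is within $Cs^\alpha$ in $C^1$ of the one with frozen coefficients.

\section{Continuity of the arrival time}\label{sec:cont}
We first integrate the equation in time. For a function $v$ of $(t,x)$ let
\[
\cJ[v](t):=a(t)\nabla v(t)-\int_0^t\partial_sa(s)\nabla v(s)\,\ud s.
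\]
Integration by parts gives $\cJ[w](t)=\int_0^ta\nabla p\,\ud s$.

\begin{lemma}\label{lem:basic}
For a.e.\ $t$ we have $-\dv(a\nabla p)\le L$ in $\Omega$. The function $\chi$ has a version that is non-decreasing and left-continuous in $t$. For this version and every $t\in(0,S)$, we have $\chi(t)=1$ a.e.\ on $\{w(t)>0\}$ and
\begin{equation}\label{eq:int}
\dv\cJ[w](t)=g(t):=h(t)\chi(t)-\int_0^t(q+\partial_sh)\chi\,\ud s\quad\text{in }\Omega.
\end{equation}
If $w(t)=0$ on a ball, then $\chi=0$ on that ball up to time $t$.
\end{lemma}
\begin{proof}
The first step is a standard complementarity argument (cf.\ \cite{MRS}). By \eqref{eq:weak}, the derivative $\partial_t(h\chi)=\dv(a\nabla p)+(q+\partial_th)\chi$ is locally in $L^2(H^{-1})$. Take $0\le\varphi\in C_c^\infty((0,S)\times\Omega)$ and $\zeta=\varphi\min(p/\eta,1)$ with $\eta>0$. Since $\chi\le1$, with equality where $\zeta>0$, for small $\tau$ of either sign
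\[
\iint\big[(h\chi)(t+\tau)-(h\chi)(t)\big]\zeta(t)\le\iint\big[h(t+\tau)-h(t)\big]\zeta(t).
\]
Divide by $\tau$ and let $\tau\to0$ from both sides. This gives $\int\langle\partial_t(h\chi),\zeta\rangle=\iint\zeta\,\partial_th$, hence $\iint a\nabla p\cdot\nabla\zeta=\iint q\zeta$. Dropping the non-negative term that contains $1/\eta$ and letting $\eta\to0$, we find
\[
\iint a\nabla p\cdot\nabla\varphi\le\iint q\chi\varphi.
\]
This proves the first claim. With \eqref{eq:weak} it also gives $\iint\chi\,\partial_t(h\varphi)\le0$. No spatial derivative appears here, so by approximation we may replace $\varphi$ with $\varphi/h$. Hence $\chi$ is non-decreasing in $t$.

If $w(t,x)>0$, then $p(s,x)>0$ for a set of $s<t$ of positive measure, so $\chi(t,x)=1$. Testing \eqref{eq:weak} with approximations of $1_{[0,t)}(s)\varphi(x)$ yields \eqref{eq:int} for a.e.\ $t$, and then for all $t$ by left-continuity. Finally, if $w(t)=0$ on a ball, then $g(s)=0$ there for $s\le t$. Gronwall's lemma gives $\chi=0$.
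\end{proof}

\begin{lemma}\label{lem:grad}
If $t<S$, $r\le1$ and $B_{2r}(y)\Subset\Omega$, then with a universal $C$
\begin{equation}\label{eq:grad}
\sup_{s\le t}\|\nabla w(s)\|_{2n,r}\le C\big(r^{-1}\|w(t)\|_{1,2r}+r\big).
\end{equation}
In particular, $w$ is continuous on $[0,S)\times\Omega$.
\end{lemma}
\begin{proof}
Replacing $p$ with $r^{-2}p(t,y+r\,\cdot)$, we may take $r=1$ and $y=0$. Put $N=\|w(t)\|_{1,2}+1$. By Lemma \ref{lem:basic}, the local maximum principle \cite[Thm.\ 4.1]{HL} and Caccioppoli's inequality,
\[
\sup_{B_{3/2}}p(s)+\|\nabla p(s)\|_{2,3/2}\le C(\|p(s)\|_{1,2}+1)\quad\text{for a.e.\ }s.
\]
Integrating in time, we bound $w(s)$ in $L^\infty(B_{3/2})$ and in $H^1(B_{3/2})$ by $CN$, for all $s\le t$.

Suppose that $\nabla w(s)$, $s\le t$, is bounded by $CN$ in $L^m$ of a ball $B\subset B_{3/2}$, where $2\le m<2n$. For $\eta\in C_c^\infty(B)$,
\[
\dv\cJ[\eta w]=\eta g+\nabla\eta\cdot\cJ[w]+\dv\big(\cJ[\eta w]-\eta\cJ[w]\big).
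\]
The last bracket contains no derivative of $w$, so it is bounded by $CN$. Hence the right-hand side is bounded by $CN$ in $W^{-1,m'}(B)$, where $\frac1{m'}=\max(\frac1m-\frac1n,\frac1{2n})$.

The operators $\dv(a(s)\nabla)$ are isomorphisms from $W_0^{1,m'}(B)$ to $W^{-1,m'}(B)$, uniformly in $s$ \cite{AQ}. By Picard iteration, the Volterra equation $\dv\cJ[v]=\dv\cJ[\eta w]$ has a solution $v$ bounded by $CN$ in $L^\infty(0,t;W_0^{1,m'}(B))$. By Gronwall's lemma it has only one solution in $L^\infty(0,t;H_0^1(B))$, so $v=\eta w$. The bound holds at every $s\le t$, because $w$ is continuous in time with values in $H^1_{loc}$. Finitely many such steps, on shrinking balls, give \eqref{eq:grad}. Thus $w(s)$ is locally H\"older continuous, uniformly in $s$, and joint continuity follows.
\end{proof}

We can now define the \emph{arrival time} and the \emph{free boundary} by
\[
T(x):=\inf\{t\in(0,S):w(t,x)>0\},\qquad\Gamma_t:=\Omega\cap\partial\{T<t\},
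\]
with $\inf\varnothing=S$. The set $\{w>0\}=\{t>T(x)\}$ is open, and $\chi=1$ on it. By \eqref{eq:weak}, for a.e.\ $t$,
\begin{equation}\label{eq:super}
-\dv(a\nabla p)=q\ge0\quad\text{in }\{w(t)>0\}.
\end{equation}
At such times $p(t)$ is continuous on $\{w(t)>0\}$. Our last assumption is that the pressure does not switch off.

\begin{assumption}\label{ass:P}
The essential infimum of $p$ on every compact subset of $\{w>0\}$ of positive measure is positive.
\end{assumption}

This holds whenever $q\ge q_0>0$. Indeed, if $\overline{B_r(y)}\subset\{w(t)>0\}$, then \eqref{eq:super} and the lower bound for the Green function give $p(t,y)\ge cq_0r^2$. In Example (i) this is the usual congestion condition $\inf(f-\dv b)>0$. We shall see that the assumption holds automatically for dams. It cannot simply be dropped: when $q=0$, a flow can be stopped for a while by turning off the injection, and then $T$ jumps.

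The aim of this section is the following result.

\begin{theorem}\label{thm:cont}
Under Assumption \ref{ass:P}, the arrival time $T$ is continuous on $\Omega$. On $\{T<S\}$ it is locally H\"older continuous of every order less than one. Moreover, $\chi=1_{\{t>T(x)\}}$ a.e., and $\Gamma_t=\{T=t\}$ for every $t\in(0,S)$.
\end{theorem}

The proof needs three lemmas. Given $(t,y)$ and $r$, let $V^{t,y,r}$ be the model solution in $B_r(y)$ with $a_0=a(t,y)$, $h_0=h(t,y)$ and boundary data $w(t)$. Put
\[
M(r):=\sup_{B_r(y)}w(t),\qquad\theta(t,y,r):=r^\alpha+\Big(t-\inf_{B_{2r}(y)}T\Big)^+.
\]
The second term of $\theta$ is the length of the memory at scale $r$.

\begin{lemma}\label{lem:comp}
If $r\le1$ and $B_{2r}(y)\Subset\Omega$, then with a universal $C$
\[
|w(t)-V^{t,y,r}|\le C\,\theta(t,y,r)\,\big(M(2r)+r^2\big)\quad\text{in }B_r(y).
\]
\end{lemma}
\begin{proof}
Write $w=w(t)$ and $V=V^{t,y,r}$. By \eqref{eq:int},
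\[
\dv(a_0\nabla w)=h_0\chi(t)+R-\dv F,\qquad F:=\cJ[w](t)-a_0\nabla w,\quad R:=g(t)-h_0\chi(t).
\]
Before the time $\inf_{B_{2r}(y)}T$, both $w$ and $\chi$ vanish on $B_{2r}(y)$. So Assumption \ref{ass:coef} and \eqref{eq:grad} give $|R|\le C\theta$ on $B_r(y)$ and $\|F\|_{2n,r}\le C\theta(r^{-1}M(2r)+r)$.

Let $z\in H_0^1(B_r(y))$ solve $\dv(a_0\nabla z)=R-\dv F$. By (E1), $k:=\sup|z|\le C\theta(M(2r)+r^2)$. The function $v=w-z-V$ belongs to $H_0^1(B_r(y))$ and satisfies
\[
\dv(a_0\nabla v)=h_0(\chi(t)-1_{\{V>0\}}).
\]
Where $v>k$ we have $w>0$, so the right-hand side is non-negative. Where $v<-k$ we have $V>0$, so it is non-positive. Testing with $(v-k)^+$ and $(-v-k)^+$ gives $|v|\le k$. Hence $|w-V|\le2k$.
\end{proof}

We now localise at the beginning of a possible waiting interval. Fix $x_0\in\Omega$ with
\[
t_0:=\lim_{r\downarrow0}\,\inf_{B_r(x_0)}T<S.
\]
Given a small $\delta>0$ with $t_0+\delta<S$, choose $\varrho\in(0,\delta)$ such that $B_{8\varrho}(x_0)\Subset\Omega$ and $T>t_0-\delta$ on this ball. Then
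\begin{equation}\label{eq:window}
\theta(t,y,r)\le\theta_\delta:=2\delta+(2\delta)^\alpha\qquad\text{for }t\le t_0+\delta,\ \ y\in B_{2\varrho}(x_0),\ \ r\le2\varrho.
\end{equation}

\begin{lemma}\label{lem:growth}
If $\delta$ is below a universal constant, there is $r_1\in(0,\varrho)$ such that, for $t\le t_0+\delta$, $y\in B_{2\varrho}(x_0)$ and $r\le r_1$,
\begin{align}
&M(r)\le C\big(w(t,y)+r^2\big),\label{eq:growth}\\
&|w(t)-V^{t,y,r}|\le C\,\theta(t,y,r)\big(w(t,y)+r^2\big)\quad\text{in }B_r(y),\label{eq:close}\\
&M(r)\ge c_0r^2\quad\text{if }y\in\overline{\{w(t)>0\}}.\label{eq:nondeg}
\end{align}
The constant $C$ is universal, while $r_1$ depends on the solution.
\end{lemma}
\begin{proof}
Apply (O1) and Lemma \ref{lem:comp} in $B_{2s}(y)$, with $s\le\varrho$. For small $\delta$ we get
\[
M(s)\le C(w(t,y)+s^2)+\tfrac1{64}M(4s).
\]
Iterating until the radius exceeds $\varrho$,
\[
M(s)\le C(w(t,y)+s^2)+(s/\varrho)^3\sup_{B_{6\varrho}(x_0)}w(t_0+\delta).
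\]
Choose $r_1$ so that the last term is at most $s^2$ for $s\le2r_1$. This proves \eqref{eq:growth}, and Lemma \ref{lem:comp} then gives \eqref{eq:close}.

Suppose that $M(r)\le c_0r^2$. Then $V^{t,y,r}\le c_0r^2$ by the maximum principle, so $V^{t,y,r}$ vanishes in $B_{r/2}(y)$ by (O2). By \eqref{eq:close}, $M(r/2)\le2C\theta_\delta r^2\le c_0(r/2)^2$ if $\delta$ is small. Induction gives $w(t,y)=0$. This proves \eqref{eq:nondeg} when $w(t,y)>0$, and the general case follows by continuity.
\end{proof}

Estimate \eqref{eq:growth} plays the role of the vanishing Cauchy data. If $y$ is still dry at time $t$, the pressure near $y$, integrated over all earlier times, is $O(r^2)$. The next lemma gives the competing lower bound.

\begin{lemma}\label{lem:hopf}
Let Assumption \ref{ass:P} hold and let $\eps\in(0,\frac12]$. If $\delta$ is small enough, depending on $\eps$, there is $c>0$ such that for a.e.\ $t\le t_0+\delta$
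\begin{equation}\label{eq:almost}
p(t,x)\ge c\,w(t,x)^{(1+\eps)/2}\qquad\text{for all }x\in B_\varrho(x_0)\cap\{w(t)>0\}.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1.} We claim that there is a universal $c_1\in(0,1)$ with the following property. For each $K\ge1$ there is $R\ge4K$ such that every model solution in $B_R$ with $V(0)\in[\frac12,2]$ satisfies $V\ge\frac15$ on some closed ball $\overline{B_K(z)}$ with $|z|=K-c_1$.

Otherwise take counterexamples with $R\to\infty$. By (O1), a subsequence converges locally uniformly to a model solution $V$ in $\R^n$ with bounded Hessian, $V(0)\ge\frac12$ and $|\nabla V(0)|\le C$. By (O3), $V(x)\ge\frac12+\nabla V(0)\cdot x$. So $V\ge\frac14$ on a half-space $\{x\cdot\nu\ge-c_1\}$, where $c_1=1/(4C)$. This half-space contains $\overline{B_K((K-c_1)\nu)}$, which is a contradiction.

\emph{Step 2.} Fix $K$, take $R$ from Step 1, and choose $\delta$ so that $C\theta_\delta(1+R^2)\le\frac1{10}$, with $C$ as in \eqref{eq:close}. Fix $d_0\le1$ with $Rd_0\le\min(r_1,s_*)$ and $Kd_0\le\varrho/8$. Let $t\le t_0+\delta$ be a time at which \eqref{eq:super} holds, and omit it from the notation. Let $x\in B_{3\varrho/2}(x_0)$ satisfy $w(x)=d^2$ with $0<d<d_0$.

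By \eqref{eq:close}, $|w-V^{t,x,Rd}|\le d^2/10$. Step 1, applied to $d^{-2}V^{t,x,Rd}(x+d\,\cdot)$, gives a ball $B=B_{Kd}(z)$ with
\[
\overline B\subset\{w>0\},\qquad x\in B,\qquad\dist(x,\partial B)=c_1d.
\]
By \eqref{eq:nondeg} there is $x'\in\overline{B_{Kd/4}(z)}$ with $w(x')\ge c_0K^2d^2/16$. Applying \eqref{eq:growth} with centres near $x'$, we get $w\ge(c_2Kd)^2$ on $\overline{B_{\sigma Kd}(x')}$, for universal $c_2$ and $\sigma\le\frac14$. Let $\hat x$ minimise $p$ on this last ball. By \eqref{eq:super} and (E2),
\begin{equation}\label{eq:chain}
p(x)\ge\frac{c_3}K\,p(\hat x),\qquad\sqrt{w(\hat x)}\ge c_2Kd,\qquad|\hat x-x|\le2Kd,
\end{equation}
where $c_3$ is universal.

\emph{Step 3.} Since $c_2$ and $c_3$ do not depend on $K$, we can choose $K$ with $c_2K\ge2$ and $K/c_3\le(c_2K)^{1+\eps}$. Start from $x\in B_\varrho(x_0)$ with $w(x)=d^2$, $0<d<d_0$, and iterate \eqref{eq:chain} until $w\ge d_0^2$. The total displacement is at most $4Kd_0\le\varrho/2$, so Step 2 applies each time. The number $j$ of steps satisfies $(c_2K)^{j-1}d\le1$.

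The chain ends in the compact set $\{t\le t_0+\delta,\ |x-x_0|\le3\varrho/2,\ w\ge d_0^2\}$. Apply Assumption \ref{ass:P} to a compact neighbourhood of this set. It gives $m_0>0$ such that $p(t)\ge m_0$ on the set, for a.e.\ $t$. Therefore
\[
p(x)\ge(c_2K)^{-j(1+\eps)}m_0\ge(c_2K)^{-(1+\eps)}m_0\,d^{1+\eps}.
\]
If $w(x)\ge d_0^2$ from the start, then \eqref{eq:almost} follows from $p\ge m_0$ and the boundedness of $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Let $x_0,t_0$ be as above and take $\delta$ from Lemma \ref{lem:hopf}. Since $\partial_tw=p$, estimate \eqref{eq:almost} says that $w^{(1-\eps)/2}$ grows at least linearly in time once it is positive. Integrating, first for a.e.\ $x$ and then for all $x$ by continuity, we obtain
\begin{equation}\label{eq:wait}
t-T(x)\le C\,w(t,x)^{(1-\eps)/2}\qquad\text{for }t\le t_0+\delta,\ \ x\in B_\varrho(x_0).
\end{equation}
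Let $x,y\in B_\varrho(x_0)$ with $|x-y|<r_1$, and let $t=\min(T(y),t_0+\delta)$. Then $w(t,y)=0$, so $w(t,x)\le C|x-y|^2$ by \eqref{eq:growth}. Hence $T(x)\ge t-C|x-y|^{1-\eps}$.

Thus $\min(T,t_0+\delta)$ is H\"older continuous of order $1-\eps$ near $x_0$. It follows that $T(x_0)=t_0$ and that $T$ itself is H\"older continuous near $x_0$. At the remaining points of $\Omega$ the lower limit of $T$ equals $S$, so $T$ is continuous there too.

The formula for $\chi$ follows from Lemma \ref{lem:basic} and the continuity of $T$. Continuity also gives $\Gamma_t\subset\{T=t\}$. Conversely, let $T(x_0)=t_0<S$. Apply \eqref{eq:nondeg} at $x_0$ and times $t>t_0$, and let $t\downarrow t_0$. This gives $\sup_{B_r(x_0)}w(t_0)\ge c_0r^2$ for small $r$, so $x_0\in\Gamma_{t_0}$.
\end{proof}

\begin{remark}
In \cite{CDP} the boundary is monotone in each variable, so a discontinuity produces a flat face with a slab of continuation region next to it. Two integrations across the slab then give the contradiction. Here a discontinuity produces only a segment, and nothing is known in advance about the saturated region around it. Lemma \ref{lem:growth} replaces the two integrations, and Step 1 of Lemma \ref{lem:hopf} replaces the slab.
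\end{remark}

\begin{remark}
It is essential that $\Omega$ be initially dry. An acute corner of the initial patch can persist for a positive time even without drift \cite{KLV}. In our argument this hypothesis provides the starting time $t_0$, at which the memory is empty.
\end{remark}

\section{Regularity of the free boundary}\label{sec:reg}
Assumption \ref{ass:P} is in force until Section \ref{sec:dam}. Fix $x_0$ with $t_0=T(x_0)<S$. Take $\eps=\alpha/16$, and take $\delta,\varrho$ as in Lemma \ref{lem:hopf}. From now on constants may depend on the solution, but not on the point or the scale under consideration.

Let $t\le t_0+\delta$, $y\in B_{\varrho/2}(x_0)$ and $r\le r_1/4$, and suppose that $w(t,y)\le r^2$. By \eqref{eq:growth} and \eqref{eq:wait}, $T\ge t-Cr^{1-\eps}$ on $B_{2r}(y)$. Hence $\theta(t,y,r)\le Cr^\alpha$, and \eqref{eq:close} improves to
\begin{equation}\label{eq:power}
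|w(t)-V^{t,y,r}|\le C_1r^{2+\alpha}\quad\text{in }B_r(y),\qquad\text{whenever }w(t,y)\le r^2.
\end{equation}
This gain of a power allows us to remove $\eps$ from \eqref{eq:almost}.

\begin{theorem}\label{thm:lip}
Every point $(T(x_0),x_0)$ with $T(x_0)<S$ has a neighbourhood in which $p\ge c\sqrt w$ a.e., for some $c>0$. Consequently, $T$ is locally Lipschitz on $\{T<S\}$.
\end{theorem}
\begin{proof}
Fix a time $t\le t_0+\delta$ at which \eqref{eq:super} and \eqref{eq:almost} hold, and omit it from the notation. Let $y\in B_{\varrho/2}(x_0)$ with $w(y)=d^2>0$. In view of \eqref{eq:almost}, it suffices to prove $p(y)\ge cd$ when $d$ is small.

Let $s_j=4^{-j}s_0$, where $s_0\le r_1/4$ is small and independent of $t$ and $y$. Let $k\ge0$ satisfy $s_{k+1}<d\le s_k$. For $j\le k$ put $V_j=V^{t,y,s_j}$. Then \eqref{eq:power} holds for $V_j$, and $V_j(y)\le2s_j^2$, so all the bounds in (O1) apply. We show by induction on $j\le k$ that
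\begin{equation}\label{eq:ind}
p\ge\kappa_j|\nabla V_j|-s_j^{1+\alpha/3}\quad\text{in }B_{s_j/2}(y)\cap\{w>0\},\qquad\kappa_{j+1}:=\kappa_j(1-s_j^{\alpha/8}).
\end{equation}
Since $|\nabla V_0|\le Cs_0$ in $B_{s_0/2}(y)$, this holds for $j=0$ with $\kappa_0=s_0^{\alpha/3}/C\le1$. For small $s_0$ we have $\kappa_j\ge\kappa_0/2$ for all $j$.

Assume \eqref{eq:ind} for some $j<k$. Write $r=s_j$, $V=V_j$, $\kappa=\kappa_{j+1}$ and $\mu=r^{\alpha/4-1}$. In $B_r(y)$ we have $w\le Cr^2$, so \eqref{eq:almost} gives $p\ge cr^{\eps-1}w$. As $\alpha/8+\eps<\alpha/4$, for small $s_0$ we get $r^{\alpha/8}p\ge\mu w$. Split $p=(1-r^{\alpha/8})p+r^{\alpha/8}p$, and use \eqref{eq:ind} and \eqref{eq:power}. The result is
\begin{equation}\label{eq:reserve}
p\ge\kappa|\nabla V|+\mu V-2r^{1+\alpha/3}\quad\text{in }B_{r/2}(y)\cap\{w>0\}.
\end{equation}

We claim that
\begin{equation}\label{eq:gain}
p(x_1)\ge\kappa|\nabla V(x_1)|-Cr^{1+\alpha/2}\qquad\text{for all }x_1\in B_{r/4}(y)\cap\{w>0\}.
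\end{equation}
Let $\mathcal O=B_{r/4}(x_1)\cap\{V>2C_1r^{2+\alpha}\}$. By \eqref{eq:power}, the closure of $\mathcal O$ lies in $B_{r/2}(y)\cap\{w>0\}$. If $x_1\notin\mathcal O$, then \eqref{eq:gain} follows from $|\nabla V|\le C\sqrt V$. Otherwise, for a unit vector $e$, set
\[
\Psi(x):=\kappa\,\partial_eV(x)+\mu V(x)-\frac{\mu h_0}{2\tr a_0}|x-x_1|^2.
\]
In $\mathcal O$ we have $\dv(a_0\nabla\Psi)=0$ and $|\nabla\Psi|\le C$. So \eqref{eq:super} gives
\[
\dv\big(a\nabla(\Psi-p)\big)\ge\dv F,\qquad F:=(a-a_0)\nabla\Psi,\quad|F|\le Cr^\alpha.
\]
On the part of $\partial\mathcal O$ where $|x-x_1|=r/4$, estimate \eqref{eq:reserve} yields $\Psi-p\le2r^{1+\alpha/3}-cr^{1+\alpha/4}\le0$. On the rest of $\partial\mathcal O$ we have $V=2C_1r^{2+\alpha}$, so $\Psi-p\le\Psi\le Cr^{1+\alpha/2}$. By (E1), $\Psi(x_1)-p(x_1)\le Cr^{1+\alpha/2}$. Since $V\ge0$ and $e$ is arbitrary, \eqref{eq:gain} follows.

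In $B_{r/8}(y)$ we have $|V_j-V_{j+1}|\le Cr^{2+\alpha}$ and $|D^2(V_j-V_{j+1})|\le C$. By interpolation, $|\nabla V_j-\nabla V_{j+1}|\le Cr^{1+\alpha/2}$ there. For small $s_0$ we have $Cr^{1+\alpha/2}\le(r/4)^{1+\alpha/3}$, so \eqref{eq:gain} implies \eqref{eq:ind} for $j+1$. The constants in this step do not involve $\kappa_0$, so $s_0$ can be fixed first.

We now use \eqref{eq:ind} with $j=k$, where $d\le s_k<4d$. By \eqref{eq:growth}, $w\ge cd^2$ on $B_{c_4d}(y)$ for some $c_4\le\frac14$. For small $d$, \eqref{eq:power} shows that $V_k>0$ on this ball, so $\dv(a_0\nabla V_k)=h_0$ there. The divergence theorem on $B_{c_4d/4}(y)$ gives a point at which $|\nabla V_k|\ge cd$. Since $|D^2V_k|\le C$, we have $|\nabla V_k|\ge cd/2$ on a ball of radius $c'd$ inside $B_{c_4d/2}(y)$. On that ball \eqref{eq:ind} gives $p\ge c''\kappa_0d$, provided that $d$ is small. Finally (E2) yields $p(y)\ge cd$.

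Thus $\partial_t\sqrt w\ge c$ where $w>0$. This is \eqref{eq:wait} with $\eps=0$, near $x_0$. The proof of Theorem \ref{thm:cont} then shows that $T$ is Lipschitz near $x_0$.
\end{proof}

We next prove Caffarelli's alternative. Recall that the dry region at time $t$ is $\{T\ge t\}$.

\begin{theorem}\label{thm:reg}
There is a universal $\gamma\in(0,\alpha)$ such that, for each $t_0\in(0,S)$ and $x_0\in\Gamma_{t_0}$, exactly one of the following holds.
\begin{itemize}
\item[(a)] The dry region $\{T\ge t_0\}$ has density zero at $x_0$.
\item[(b)] Near $x_0$ the function $T$ is strictly monotone in some direction, and its level sets $\Gamma_t$ are graphs in that direction with uniformly bounded $C^{1,\gamma}$ norms.
\end{itemize}
For a.e.\ $t$, the set $\Gamma_t$ has locally finite $\cH^{n-1}$ measure, and its points of type {\rm(a)} form a relatively closed $\cH^{n-1}$-null set.
\end{theorem}
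\begin{proof}
Clearly (b) excludes (a). Suppose that (a) fails. For $y$ near $x_0$ let $w^y=w(T(y),\cdot)$. Let $U^y_\nu$ be the function $U_\nu$ with coefficients frozen at $(T(y),y)$, and put
\[
E(y,r):=\min_{|\nu|=1}\ r^{-2}\sup_{x\in B_r(y)}|w^y(x)-U^y_\nu(x-y)|.
\]
Since $y\in\Gamma_{T(y)}$, both \eqref{eq:nondeg} and \eqref{eq:power} hold at $(T(y),y)$ for all small $r$.

\emph{Step 1.} Choose radii $\tau_j\to0$ along which the density of the dry region at $x_0$ stays bounded below. By \eqref{eq:power} and (O1), a subsequence of $\tau_j^{-2}w(t_0,x_0+\tau_j\,\cdot)$ converges locally uniformly to a model solution $V$ in $\R^n$ with bounded Hessian. By \eqref{eq:nondeg}, $0\in\partial\{V>0\}$. By uniform convergence, $\{V=0\}$ has positive measure. So (O3) gives $\liminf_{r\to0}E(x_0,r)=0$.

\emph{Step 2.} We claim that if $r$ is small and $E(y,r)\le\eps_0/2$, then
\begin{equation}\label{eq:flat}
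E(y,sr)\le C_2\big(s^{\gamma_0}+r^{\alpha/2}/s\big)\qquad\text{for }r^{\alpha/2}\le s\le1.
\end{equation}
Rescale $w^y$ and $V^{T(y),y,r}$ to functions $\tilde w$ and $\tilde V$ on $B_1$. Then $|\tilde w-\tilde V|\le C_1r^\alpha$, so (O4) applies to $\tilde V$. Since $\tilde V(0)\le C_1r^\alpha$, the function $\tilde V$ vanishes at some point within $Cr^{\alpha/2}$ of the origin. By \eqref{eq:nondeg}, it is also positive at some point within $Cr^{\alpha/2}$ of the origin. Hence there is $z\in\partial\{\tilde V>0\}$ with $|z|\le Cr^{\alpha/2}$. The expansion at $z$ gives
\[
|\tilde w-U^y_{\nu_z}|\le C(r^\alpha+s^{2+\gamma_0}+s\,r^{\alpha/2})\quad\text{in }B_s,
\]
which proves \eqref{eq:flat}.

\emph{Step 3.} Fix $\bar s\in(0,1)$ with $C_2\bar s^{\gamma_0}\le\eps_0/4$. By Step 1 there is a small $\bar r$ such that $\bar r^{\alpha/2}\le\bar s$, $C_2\bar r^{\alpha/2}/\bar s\le\eps_0/4$ and $E(x_0,\bar r)<\eps_0/2$. By continuity, $E(y,\bar r)<\eps_0/2$ for $y$ near $x_0$. Then \eqref{eq:flat} gives $E(y,\bar s^k\bar r)\le\eps_0/2$ for all $k$.

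Given a small $\tau$, choose $r=\bar s^k\bar r$ with $r^{1+\alpha/4}\le\tau<(r/\bar s)^{1+\alpha/4}$, and apply \eqref{eq:flat} with $s=\tau/r$. We obtain $E(y,\tau)\le C\tau^\gamma$ with $\gamma=\gamma_0\alpha/5$. The optimal vectors at scales $\tau$ and $\tau/2$ therefore differ by at most $C\tau^\gamma$. They converge to a vector $\nu(y)$, and
\begin{equation}\label{eq:exp}
|w^y(x)-U^y_{\nu(y)}(x-y)|\le C|x-y|^{2+\gamma}\qquad\text{for }x,y\text{ near }x_0.
\end{equation}

\emph{Step 4.} By \eqref{eq:exp} and the continuity of $w$ and $T$, the map $y\mapsto\nu(y)$ is continuous. By \eqref{eq:exp} and \eqref{eq:nondeg},
\begin{align*}
T(x)<T(y)&\quad\text{if }(x-y)\cdot\nu(y)>C|x-y|^{1+\gamma/2},\\
T(x)>T(y)&\quad\text{if }(x-y)\cdot\nu(y)<-C|x-y|^{1+\gamma/2}.
\end{align*}
For the second line, note that if $T(x)\le T(y)$ then \eqref{eq:nondeg} applies to $w^y$ in the ball of radius $|(x-y)\cdot\nu(y)|$ around $x$, where $U^y_{\nu(y)}(\cdot-y)$ vanishes. Hence, near $x_0$, the function $T$ is strictly decreasing in the direction $\nu(x_0)$, and its level sets are $C^1$ graphs with normal $\nu$.

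Let $T(y)=T(y')$ and $s=|y-y'|$. On $B_s(y+4s\nu(y))$ the expansions \eqref{eq:exp} at $y$ and at $y'$ are both quadratic polynomials, and they differ by at most $Cs^{2+\gamma}$. Comparing their Hessians gives $|\nu(y)-\nu(y')|\le Cs^\gamma$. This proves (b).

\emph{Step 5.} Condition (b) is open. If $T$ is differentiable at a point with $\nabla T\ne0$, the dry region has density $\frac12$ there, so (b) holds. By Rademacher's theorem, $\nabla T=0$ a.e.\ on the set of points of type (a). The last assertion now follows from the coarea formula for the locally Lipschitz function $T$.
\end{proof}

Since $\Phi_t$ is a $C^{1,\alpha}$ diffeomorphism, these results transfer to the original variables.

\begin{corollary}
In Example {\rm(i)} of Section \ref{sec:ex}, assume that $\inf(f-\dv b)>0$. Then $T$ is locally Lipschitz on $\{T<S\}$. For a.e.\ $t$, the density $\rho(t)$ coincides in $\Phi_t(\Omega)$ with the indicator function of the open set $\Phi_t(\{T<t\})$. For every $t\in(0,S)$, the boundary of this set in $\Phi_t(\Omega)$ is $C^{1,\gamma}$ near each point where the complement has positive upper density. In particular, it is $C^{1,\gamma}$ wherever it is a Lipschitz graph separating the two regions.
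\end{corollary}

\subsection{The free surface of a dam}\label{sec:dam}
Let $(u,\rho)$ solve \eqref{eq:dam} in $D$. The function $u$ is continuous by the De Giorgi--Nash theorem. Let $\Phi_t$ be the flow of $-G$ and let $D_0\subset D$ be an open set on which $\rho=0$ a.e. We denote by $D_+$ the open set of points $\Phi_t(x)$, with $x\in D_0$ and $t\ge0$, whose trajectory up to time $t$ stays in $D$. For an isotropic dam, $D_+$ consists of the points that lie vertically below the dry zone $D_0$.

\begin{theorem}\label{thm:dam}
Let $A$ be symmetric, locally uniformly elliptic and locally Lipschitz, and let $G\in C^{1,\alpha}_{loc}(D)$ satisfy $\dv G\ge0$. Then $\rho=1_{\{u>0\}}$ a.e.\ in $D_+$, and $\partial\{u>0\}\cap D_+$ is locally a $C^{1,\gamma}$ hypersurface transversal to $G$, for some $\gamma>0$. If $A$ and $G$ are $C^\infty$, this hypersurface is $C^\infty$.
\end{theorem}
\begin{proof}
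Take a point $\Phi_{t_0}(x_0)\in D_+$ with $x_0\in D_0$. Choose a ball $\Omega\Subset D_0$ around $x_0$ and $S>t_0$ such that $\Phi_t(\overline\Omega)\subset D$ for $t\le S$. As in Section \ref{sec:ex}, the functions $p=u(\Phi_t)$ and $\chi=\rho(\Phi_t)$ solve \eqref{eq:main}.

We first check Assumption \ref{ass:P}. On the open set $\mathcal W=\{\Phi_t(x):w(t,x)>0\}$ we have $\rho=1$ a.e., so $u$ is a non-negative supersolution there. If $w(t,x)>0$, there is $s\in(0,t)$ with $p(s,x)>0$. Since $p$ is continuous, $w(s,x)>0$, and so the trajectory of $x$ lies in $\mathcal W$ from time $s$ to time $t$. The strong maximum principle gives $p(t,x)>0$. Hence $\{p>0\}=\{w>0\}$, and Assumption \ref{ass:P} follows from the continuity of $p$. Theorem \ref{thm:cont} now gives $\rho=1_{\{u>0\}}$ a.e.\ near $\Phi_{t_0}(x_0)$, and
\[
\{u>0\}\cap\Phi_t(\Omega)=\Phi_t(\{T<t\})\qquad\text{for }0<t<S.
\]

Suppose that $\Phi_{t_0}(x_0)\in\partial\{u>0\}$, so that $t_0>0$ and $x_0\in\Gamma_{t_0}$. Since $p(t,\Phi_{-s}x_0)=p(t-s,x_0)$, we have $T(\Phi_{-s}x_0)=t_0+s$ for small $s>0$. In particular $G(x_0)\ne0$. By Theorem \ref{thm:lip},
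\[
T(x)\ge t_0+s-C|x-\Phi_{-s}(x_0)|\quad\text{near }x_0.
\]
So $\{T\ge t_0\}$ contains a truncated open cone with vertex $x_0$ and axis $G(x_0)$. This excludes case (a) of Theorem \ref{thm:reg}, and it shows that $G(x_0)$ is not tangent to $\Gamma_{t_0}$. The map $\Phi_{t_0}$ preserves the field $G$, so the $C^{1,\gamma}$ statement follows.

For smooth data we use the hodograph transform of \cite{KN}. By \cite[Sec.\ 8.11]{GT}, $u$ is $C^{1,\gamma}$ up to the free surface. Equation \eqref{eq:dam} reads
\[
\int_{\{u>0\}}(A\nabla u+G)\cdot\nabla\varphi=0\qquad\text{for all }\varphi\in C_c^1(D_+).
\]
So $A\nabla u+G$ is tangent to the free surface, and transversality gives $\nabla u\ne0$ there. Rotate so that $\partial_nu>0$ near the point. Put $\xi=(x',u(x))$, and write the inverse map as $x_n=\psi(\xi)$, where $\xi_n\ge0$. With $N=(-\nabla'\psi,1)$, the last identity becomes $\int_{\{\xi_n>0\}}\cA\cdot\nabla\zeta=0$ for all $C^1$ functions $\zeta$ supported near the point. Here
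\[
\cA^i=(AN)^i+\psi_nG^i\quad(i<n),\qquad\cA^n=\frac{AN\cdot N}{\psi_n}+G\cdot N,
\]
and $A,G$ are evaluated at $(\xi',\psi)$. Differentiating with respect to $\nabla\psi$, we see that the terms in $G$ cancel in the quadratic form:
\[
\sum_{i,j}\frac{\partial\cA^i}{\partial\psi_j}\eta_i\eta_j=-A\tilde\eta\cdot\tilde\eta,\qquad\tilde\eta:=(\eta',0)+\frac{\eta_n}{\psi_n}N.
\]
The map $\eta\mapsto\tilde\eta$ is invertible. Thus $\psi\in C^{1,\gamma}$ solves a smooth quasilinear elliptic equation with its conormal boundary condition on $\{\xi_n=0\}$. Tangential difference quotients and the Schauder estimates for conormal problems \cite[Ch.\ 5]{Lie} give $\psi\in C^{2,\gamma}$, and then $\psi\in C^\infty$ by induction. The free surface is the graph of $\psi(\cdot,0)$.
\end{proof}

\section{Concluding remarks}\label{sec:last}
When the coefficients are constant, Lipschitz dependence of the free boundary on time follows from one application of the maximum principle; see \cite{Mon,FRS} for monotone families of obstacle problems. Theorem \ref{thm:lip} shows that this conclusion survives a memory term of top order. It also applies when $b=0$ and the source is only bounded, measurable and bounded away from zero. In that case it improves the H\"older estimate of \cite{CJK} to a Lipschitz one.

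For evolving flows, points of type (a) do occur, for instance when a dry island disappears. We have not studied their finer structure, nor regularity beyond $C^{1,\gamma}$ at points of type (b). Estimate \eqref{eq:power} seems a natural starting point for both questions.

Two hypotheses are used in an essential way. The sign of $q$ makes the pressure a supersolution in the saturated region, and without it the saturated region can recede along the drift. The H\"older continuity of $a$ in space makes the errors in \eqref{eq:ind} summable. Our proof therefore does not cover drifts that are merely Lipschitz, or media with discontinuous permeability.

\end{document}
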